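\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\Cl{{\mathcal C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\K{{\mathcal K}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\z{{\mathfrak z}}
\def\ssl{{\mathfrak{sl}}}
\def\la{\lambda}
\def\al{\alpha}
\def\om{\omega}
\def\ka{\kappa}
\def\eps{\varepsilon}
\def\Si{\Sigma}
\def\1{{\bf 1}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Spec{{\rm Spec}}
\def\ad{{\rm ad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum Representations of Surface Groups in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
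We prove that the quantum representations of mapping class groups for $SU(N)$
and $Sp(2N)$ are irreducible at every level and in every genus $g\geq 2$ if one
marked point is colored by the vector representation. The loops of this one
point already generate the full endomorphism algebra. For $PSU(N)$ and
$g\geq 4$ their image is dense in the projective unitary group.
\end{abstract}
\maketitle

A modular category assigns to a closed surface with colored marked points a
projective representation of its mapping class group. It is an old problem to
decide when these quantum representations are irreducible, and to find the
closures of their images (see the introductions of \cite{Ro} and \cite{KS2}).
For $SU(2)$ at prime roots of unity, irreducibility was proved by Roberts
\cite{Ro} for closed surfaces, and by Kuperberg and Ming \cite{KM} for surfaces
with boundary. Koberda and Santharoubane \cite{KS2} proved it at all levels,
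provided that one point is colored by the vector representation. Density
theorems for the $SO(3)$ theory are due to Larsen and Wang \cite{LW} and, more
recently, to Detcherry, Godfard and Santharoubane \cite{DGS}. In higher rank
there are results in genus 0, where all but one or two colors are the vector
representation (see \cite{FLW}, \cite{OR}), and there are many reducible
examples for surfaces without marked points \cite{AF}. We know of no published
analog of the rank one theorems for groups of arbitrary rank and surfaces of
genus at least 2.

Here we solve the irreducibility problem for $SU(N)$ and $Sp(2N)$ under the
hypothesis of Koberda and Santharoubane. The rank, the level, the genus
$g\geq 2$ and the colors of all other points are arbitrary. The representation
even remains irreducible on the surface group obtained by moving the point of
vector color (Theorem \ref{surject}). This is false in genus 0. For $PSU(N)$ at
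any level $k\geq 2$ prime to $N$, and $g\geq 4$, we then show that this surface
group has dense image (Theorem \ref{dense}).

The method is the Jucys-Murphy argument by which Martirosyan and Wenzl
\cite{MW} showed that the affine braid group generates
$\End(V_\la\otimes V^{\otimes n})$ in type $G_2$. One separates the summands in
a branching rule by the eigenvalues of a $V$-strand going around an arbitrary
$V_\la$, and one connects them by nonzero matrix coefficients. We apply this to
the summands obtained by cutting a handle. In rank one, a point of color $V$ was
already used to detect labels of curves in \cite{KS2}. The difficulty in higher
rank is that a single eigenvalue does not determine the label, and that the
eigenspaces are large. We overcome it by showing that every submodule sees
\emph{all} the eigenvalues.

The first section contains the tools from topological quantum field theory and
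the statement about eigenvalues just mentioned. In the second section we
specialize to $SU(N)$ and $Sp(2N)$ and prove irreducibility. The third section
treats density, and ends with comments on the cases which our method does not
reach.

\section{Quantum representations}

\subsection{Modular categories}\label{assumptions}
Let $\Cl$ be a unitary modular category with simple objects $V_\la$,
$\la\in I$, dimensions $d_\la>0$, twists $\theta_\la$ and braiding $R$. The unit
object $\1$ has the label 0, and $V_\la^*$ has the label $\la^*$. We fix a
simple object $V$, and also write $V$ for its label. The operator
$T=R_{V,V_\la}R_{V_\la,V}$ acts on a summand $V_\mu\subset V_\la\otimes V$ by
\begin{equation}\label{eigenvalue}
T_{|V_\mu}=\theta_\mu\theta_\la^{-1}\theta_V^{-1}.
\end{equation}
Let $\Spec(\la)$ be the set of these eigenvalues. Throughout this section we
assume:

\begin{enumerate}
\item[(A)] Every simple object appears in some $V^{\otimes n}$, and
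$\End(V^{\otimes n})$ is spanned by the image of the braid group for every $n$.
\item[(B)] We have $R_{V,V}=aR_{V,V}^{-1}+b1+cQ$ with $a\neq 0$. Here $Q$ is the
projection onto $\1\subset V^{\otimes 2}$ if $V\cong V^*$, and $Q=0$ otherwise.
\item[(C)] Each $V_\la\otimes V$ is multiplicity free, and $T$ has different
eigenvalues on different summands.
\item[(D)] The pair $(\Spec(\la),\Spec(\la^*))$ determines $\la$.
\end{enumerate}

\subsection{State spaces}\label{states}
By a surface $\Si$ we mean a closed connected oriented surface with finitely
many framed marked points, colored by elements of $I$. Let $M(\Si)$ be the group
of mapping classes which fix each marked point. It is generated by Dehn twists.
In positive genus the twists about nonseparating curves suffice
\cite[Ch.~4]{FM}. The Reshetikhin-Turaev theory of $\Cl$ provides a finite
dimensional Hilbert space $H(\Si)$ with the following properties, see
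\cite[Ch.~IV, V]{Tu} and \cite{BK}.

1. A colored ribbon graph in $\Si\times[0,1]$ defines a linear map between the
spaces of the two ends, whose marked points may differ. The map is invariant
under isotopy and under the relations of $\Cl$ inside a ball. Stacking
corresponds to composition, and braids act by unitaries.

2. Let $\al$ be an oriented simple closed curve which misses the marked points.
Cutting along $\al$ and capping off with two discs gives $\Si_\al$, with two new
marked points $\al^+$ and $\al^-$. There is an orthogonal decomposition
\begin{equation}\label{branching}
H(\Si)=\bigoplus_{\la\in I}H^\al_\la ,
\end{equation}
where $H^\al_\la$ is the space of $\Si_\al$ with colors $\la$ at $\al^+$ and
$\la^*$ at $\al^-$ (a tensor product if $\al$ separates). Graphs which miss
$\al\times[0,1]$ act on each summand as the corresponding graphs for $\Si_\al$.
The projection $\Pi^\al_\la$ onto $H_\la^\al$ is a linear combination of the
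operators given by $\al$ with various colors. The space of a sphere with colors
$\la_1,\dots,\la_m$ is $\Hom(\1,V_{\la_1}\otimes\dots\otimes V_{\la_m})$.

3. The group $M(\Si)$ acts projectively by unitaries, and conjugation by a
mapping class moves graphs in the natural way. Up to scalars, the Dehn twist
about $\al$ acts by $\sum\theta_\la\Pi^\al_\la$, and a pure braid acts like the
mapping class which drags the marked points along it.

\medskip
Let $p$ be a marked point of color $V$, and let $\pi(\Si,p)$ be the fundamental
group, based at $p$, of the complement of the other marked points. A loop
$\gamma\in\pi(\Si,p)$ gives a braid in which only $p$ moves. Its operator
$X_\gamma$ depends on the framing only through a scalar. We denote the span of
the $X_\gamma$ by $\A(\Si,p)$. This is a $*$-algebra, and hence it is
semisimple. The image of $\pi(\Si,p)$ in $M(\Si)$ is a normal subgroup.

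\subsection{Tangles}
We declare some marked points of color $V$ or $V^*$ to be \emph{moving}, and all
others to be \emph{fixed}. Let $\Si^\circ$ be the complement of the fixed
points. A \emph{tangle} is a framed oriented tangle in $\Si^\circ\times[0,1]$,
colored by $V$, whose ends are at the moving points. It is understood that there
are vertical strands at the fixed points.

\begin{lemma}\label{tangles}
The algebra $\End(H(\Si))$ is spanned by tangles.
\end{lemma}

\begin{proof}
The space $H(\Si)$ and its dual are spanned by graphs in handlebodies. Surgery
on $\Si\times[0,1]$ along a full system of meridians yields the connected sum of
two handlebodies. Up to nonzero scalars, connected sum has the same effect as
disjoint union, and surgery has the same effect as inserting the surgery curves
with the color $\Omega=\sum d_\mu V_\mu$. Hence $\End(H(\Si))$ is spanned by
graphs in $\Si\times[0,1]$.

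Take such a graph, and a fixed point $x$ of color $\la$. Move the two ends at
$x$ to a nearby point and join them by a segment parallel to $x\times[0,1]$.
Insert a vertical strand at $x$, and put a small $\Omega$-colored circle around
these two parallel strands. By modularity the circle acts as a nonzero multiple
of the projection onto $\1\subset V_\la\otimes V_\la^*$. So the operator has
only changed by a nonzero scalar. We may therefore assume that the graph
consists of the vertical strands and a graph in $\Si^\circ\times[0,1]$.

After removing one more point if necessary, $\Si^\circ$ retracts onto a disc
with bands attached, where the disc contains the moving points. Push all coupons
and crossings into the disc. By (A), we can replace the strands in the bands by
parallel strands of color $V$, at the cost of further coupons in the disc. The
part over the disc is now a single morphism. Every strand in a band, and every
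moving point, contributes one incoming and one outgoing $V$-strand to it. Up to
braidings and dualities it is thus an element of some $\End(V^{\otimes n})$. By
(A) it is a linear combination of braids.
\end{proof}

A component of a tangle diagram on $\Si^\circ$ is called \emph{ascending} if,
starting from its initial point or from a base point, one meets each of its
self-crossings first on the lower strand. The next lemma is the usual
unknotting argument of skein theory, see e.g. \cite{LM}.

\begin{lemma}\label{layers}
The operator of a tangle diagram with exactly two ends is a linear combination
of operators of diagrams whose components are ascending and lie in separate
layers. These diagrams arise by switching and smoothing crossings, and by
reorienting. We can require the unique arc to be always in the lowest layer, or
always in the highest one.
\end{lemma}

\begin{proof}
By (B), switching a crossing multiplies the operator by a nonzero scalar, modulo
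diagrams with fewer crossings. If the term $Q$ occurs, we use $V\cong V^*$ to
orient the smoothed diagram again, which costs a scalar. Any diagram can be
brought into the required form by switches alone. The claim follows by induction
on the number of crossings.
\end{proof}

\subsection{Two moving points}
The following is a surface version of the argument for the `old' part of a
tensor product in \cite{MW}, which is a form of Jones' basic construction.

\begin{proposition}\label{twopoints}
Let two marked points of $\Si$ have the colors $V$ and $V^*$. Assume that the
surface obtained by erasing them has a nonzero state space. Then the pure braids
of these two points span $\End(H(\Si))$.
\end{proposition}

\begin{proof}
Let these two points be the moving ones, and let $\B$ be the span of their pure
braids. Join the points by an arc, and let $\cup$ and $\cap$ be the
corresponding cup and cap. The projection $e$ onto $\1\subset V^*\otimes V$ is a
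multiple of $\cup\cap$. It is nonzero by assumption, and it lies in $\B$ by (C).

For a tangle $t$, apply Lemma \ref{layers} to $t\,\cup$, with the arc on top. An
ascending closed component can be placed in its layer so that it has only one
maximum and one minimum. It then has the form $\cap\, b\,\cup$ for a pure braid
$b$. In the same way the arc has the form $b\,\cup$. Hence $te$ is a linear
combination of products $b_0eb_1e\cdots b_me$, and these lie in $\B$. By Lemma
\ref{tangles}, $\B$ contains $\End(H(\Si))e$. Being a $*$-algebra, it contains
the two-sided ideal generated by $e$, which is all of $\End(H(\Si))$.
\end{proof}

\subsection{One moving point}
Let $p$ have the color $V$. Let $D$ be a disc which contains $p$ and exactly one
other marked point $x$, of color $\la$. The loop of $p$ around $x$ in $D$ acts
by $T$. For $V_\mu\subset V_\la\otimes V$, let $P_\mu\in\End(H(\Si))$ be the
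corresponding eigenprojection. Its image is the state space in which $x$ and $p$
are replaced by one point of color $\mu$.

\begin{proposition}\label{alleigenvalues}
Let $U\neq 0$ be an $\A(\Si,p)$-submodule of $H(\Si)$. If $P_\mu\neq 0$, then
$P_\mu U\neq 0$.
\end{proposition}

\begin{proof}
Let $p$ be the only moving point. Pushing radially away from the puncture $x$,
we can isotope any tangle so that its diagram meets $D$ only in the two end
segments of its arc. Apply Lemma \ref{layers}, with the arc at the bottom. The
closed components of the resulting diagrams still lie outside of $D$. An
ascending arc can be made monotone, so it is the braid of a loop $\gamma$. By
Lemma \ref{tangles}, $\End(H(\Si))$ is therefore spanned by products
$LX_\gamma$, where $L$ is a link over the complement of $D$. Each such $L$
commutes with $P_\mu$. So $P_\mu U=0$ would imply
$$P_\mu H(\Si)=P_\mu\End(H(\Si))U=\sum L\,P_\mu X_\gamma U=0.$$
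\end{proof}

If $\Si$ has genus $g\geq 1$, we write $\Si^-$ for the surface of genus $g-1$
with the same colors. For a nonseparating curve $\al$, let
$\A_\al\subset\A(\Si,p)$ be spanned by the loops which miss $\al$. It acts on
each summand of Eq \ref{branching} as $\A(\Si_\al,p)$.

\begin{lemma}\label{generatinglemma}
Assume that $H(\Si^-)\neq 0$, and let $\al$ be nonseparating.

(a) On any nonzero $\A_\al$-submodule of $H^\al_\la$, the sets of eigenvalues of
the loops around $\al^+$ and $\al^-$ are $\Spec(\la)$ and $\Spec(\la^*)$. No
simple $\A_\al$-module appears in two different summands $H^\al_\la$, and
$\Pi^\al_\la\in\A_\al$ for all $\la$.

(b) If $U\neq 0$ is an $\A(\Si,p)$-submodule of $H(\Si)$, then
$\Pi^\al_\la U\neq 0$ for all $\la\in I$.
\end{lemma}

\begin{proof}
(a) Choose a disc $D\subset\Si_\al$ around $p$ and $\al^+$, and let
$V_\mu\subset V_\la\otimes V$. Then $P_\mu H^\al_\la$ is the space of genus
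$g-1$ with colors $\mu$, $\la^*$ and those of the marked points of $\Si$ other
than $p$. As $V\subset V_\mu\otimes V_\la^*$, it contains a copy of $H(\Si^-)$,
so it is nonzero. Prop. \ref{alleigenvalues}, applied to $\Si_\al$, gives the
claim for $\al^+$. The same argument works for $\al^-$. By (D), the isomorphism
class of a simple submodule of $H^\al_\la$ determines $\la$. Hence the
$\Pi^\al_\la$ are central idempotents of the semisimple algebra $\A_\al$.

(b) Assume that $\Pi^\al_\la U\neq 0$, and let $V_\mu\subset V_\la\otimes V$.
Then $P_\mu\Pi^\al_\la U\neq 0$ by (a). The boundary of $D$ is a curve $\al'$ on
$\Si$ which is parallel to $\al$, with $p$ between them. Orienting it like
$\al$, we have $P_\mu\Pi^\al_\la=\Pi^\al_\la\Pi^{\al'}_\mu$. So
$\Pi^{\al'}_\mu U\neq 0$. Isotope $\al'$ onto $\al$, letting $p$ move along, and
then bring $p$ back to its place within the connected set $\Si\setminus\al$.
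This describes a loop $\gamma$ with
$X_\gamma\Pi^{\al'}_\mu X_\gamma^{-1}=\Pi^\al_\mu$. It follows that
$\Pi^\al_\mu U\neq 0$. By (A), any label can be reached from any other one by a
path of such steps $\la\to\mu$.
\end{proof}

\section{The examples $SU(N)$ and $Sp(2N)$}

\subsection{The categories}\label{categories}
Let $N\geq 2$ and $k\geq 1$. We consider the semisimple quotients of the
categories of tilting modules for the quantum groups of $SU(N)$ and $Sp(2N)$ at
level $k$. They are unitary and modular, see \cite{BK} and \cite{W}. The
parameters and the labels are as follows.
$$\begin{array}{llll}
SU(N)_k: & \ka=N+k, & q=e^{\pi i/\ka}, &
\la \text{ dominant},\ \la_1-\la_N\leq k;\\[1mm]
Sp(2N)_k: & \ka=N+k+1, & q=e^{\pi i/2\ka}, &
k\geq\la_1\geq\dots\geq\la_N\geq 0.
\end{array}$$
Short roots have squared length 2, and $\theta_\la=q^{(\la+2\rho,\la)}$. Let $V$
be the vector representation. Its weights $\om$ are the $\eps_j$, respectively
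the $\pm\eps_j$. The product $V_\la\otimes V$ is the sum of those $V_{\la+\om}$
for which $\la+\om\in I$. By Eq \ref{eigenvalue},
\begin{equation}\label{contents}
T_{|V_{\la+\om}}=q^{-2(\rho,\eps_1)}\,q^{2(\la+\rho,\om)}.
\end{equation}
Assumption (B) is the Hecke relation, respectively the Birman-Murakami-Wenzl
relation. The first half of (A) follows from the tensor product rule. The second
half is Schur-Weyl duality. It holds for the tilting modules $V^{\otimes n}$ by
\cite{DPS} and \cite{Hu}, and so it holds in the quotient category.

Now let $k\geq 2$ be prime to $N$. The $N$ invertible objects of $SU(N)_k$ then
form a modular subcategory. Its centralizer is the modular category $PSU(N)_k$,
whose labels are those in the root lattice. By \cite{Mu}, $SU(N)_k$ is the
Deligne product of these two subcategories. For $PSU(N)_k$ we let $V$ be its
unique object which is the product of the vector representation and an
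invertible object. This changes $R_{V,V}$ by a scalar and does not change the
sets $\Spec(\la)$. So $PSU(N)_k$ inherits each of the properties (A)--(D) from
$SU(N)_k$.

\begin{lemma}\label{runs}
(a) Assumptions (C) and (D) hold for $SU(N)_k$ and $Sp(2N)_k$.

(b) Let $\la$ be a label of $PSU(N)_k$. Then $\Spec(\la)$ has only one element
if and only if $\la=0$. It consists of two elements with ratio $q^{\pm 4}$ if
and only if $\la=V$.
\end{lemma}

\begin{proof}
For $SU(N)_k$, the numbers $y_j=q^{2(\la+\rho,\eps_j)}$ occupy $N$ distinct
vertices of a regular $\ka$-gon, in which the successor of $y$ is $q^2y$. They
are the eigenvalues of $\exp(2\pi i(\la+\rho)/\ka)\in SU(N)$. As
$(\la+\rho)/\ka$ lies in the fundamental alcove, the set $\{y_j\}$ determines
$\la$. Divide this set into maximal runs of consecutive vertices. We have
$\la+\eps_j\in I$ if and only if $q^2y_j$ is not occupied. So by Eq
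\ref{contents}, $\Spec(\la)$ lists the last elements of the runs, up to a fixed
factor. This shows (C). The set belonging to $\la^*$ is $\{y_j^{-1}\}$. Hence
$\Spec(\la^*)$ determines the first elements of the runs, and (D) follows.

For $Sp(2N)_k$, the integers $x_j=(\la+\rho,\eps_j)$ occupy a nonempty proper
subset of the places $1,\dots,\ka-1$. We have $\la\pm\eps_j\in I$ if and only if
$x_j\pm1$ is an empty place. As $q^2$ has order $2\ka$, the numbers
$q^{\pm 2x_j}$ are distinct, which shows (C). Moreover, $\Spec(\la)$ tells us
where an occupied place is next to an empty one, and on which side. This
determines the subset, and hence $\la$.

For (b), note that two sets $\{y_j\}$ which differ by a rotation differ by a
central element of $SU(N)$. Their labels then differ by an invertible object. So
a label of $PSU(N)_k$ is determined by its set up to rotation. There is only one
such set with a single run. If there are exactly two runs, ending in $y$ and
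$q^4y$, then $q^2y$ is empty and the runs have the lengths $N-1$ and $1$. Again
the set is unique up to rotation. The labels $0$ and $V$ do have these
properties.
\end{proof}

\subsection{Nonvanishing}
Next we check the hypothesis of Lemma \ref{generatinglemma}.

\begin{lemma}\label{nonvanishing}
Let $\Cl$ be one of the categories of Section \ref{categories}, and let $\Si$
have positive genus. Then $H(\Si)\neq 0$ if and only if the sum of the colors
lies in the root lattice. In particular, this is always the case for $PSU(N)_k$.
\end{lemma}

\begin{proof}
The condition is necessary because the fusion rules are graded by weights modulo
roots. For the converse, by Eq \ref{branching} it is enough to find, for each
label $\nu$ in the root lattice, a label $\xi$ with
$V_\xi\subset V_\xi\otimes V_\nu$. As $V_\xi$ may be multiplied by an invertible
object, the case of $PSU(N)_k$ follows from that of $SU(N)_k$.

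We use the following known additivity. If $V_\eta\subset V_\xi\otimes V_\nu$ at
level $k$ and $V_{\eta'}\subset V_{\xi'}\otimes V_{\nu'}$ at level $k'$, then
$V_{\eta+\eta'}\subset V_{\xi+\xi'}\otimes V_{\nu+\nu'}$ at level $k+k'$.
Indeed, fusion coefficients are dimensions of spaces of conformal blocks
\cite{Te}. These are the spaces of sections of line bundles on an integral
moduli stack of parabolic bundles, and the line bundle depends additively on the
level and the weights \cite{LS}. A product of nonzero sections is nonzero.

Let $\om_a$ be the fundamental weights, and $\om_0=0$. In types $A$ and $C$ all
of them have level 1, so $\nu=\om_{a_1}+\dots+\om_{a_k}$. It remains to find
labels $\xi_i,\eta_i$ of level 1 with
$V_{\eta_i}\subset V_{\xi_i}\otimes V_{\om_{a_i}}$ and $\sum\xi_i=\sum\eta_i$.

For $SU(N)_1$ fusion is addition of the indices mod $N$, and
$\sum a_i\equiv 0$. Put $b_i=a_1+\dots+a_i$ mod $N$, and take
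$\xi_i=\om_{b_{i-1}}$ and $\eta_i=\om_{b_i}$.

For $Sp(2N)_1$ the fusion rules of $\om_0,\dots,\om_N$ are those of $SU(2)_N$,
and an even number of the $a_i$ are odd. Let $m=\lfloor N/2\rfloor$. For even
$a_i$ take $\xi_i=\eta_i=\om_m$. For one half of the odd $a_i$ take
$(\xi_i,\eta_i)=(\om_m,\om_{m+1})$, and for the other half take
$(\om_{m+1},\om_m)$.
\end{proof}

\subsection{Surjectivity}
We are ready for the first main result.

\begin{theorem}\label{surject}
Let $\Cl$ be $SU(N)_k$, $Sp(2N)_k$ or $PSU(N)_k$ as in Section
\ref{categories}. Let $\Si$ be a surface of genus $g$ with $H(\Si)\neq 0$, with
a marked point $p$ of color $V$, and with any number of further marked points of
arbitrary colors. Assume that $g\geq 2$, or that $g=1$ and $H(\Si^-)\neq 0$.
Then
$$\A(\Si,p)=\End(H(\Si)).$$
In particular, $\pi(\Si,p)$ and $M(\Si)$ act irreducibly on $H(\Si)$.
\end{theorem}

\begin{proof}
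By Lemma \ref{nonvanishing} we have $H(\Si^-)\neq 0$ in all cases. By Lemma
\ref{generatinglemma}(a), $\A=\A(\Si,p)$ contains the projections $\Pi^\al_\la$
for all nonseparating curves $\al$. So it contains the Dehn twists about these
curves, and with them the operators of all elements of $M(\Si)$.

Fix a nonseparating curve $\al$. The twists about curves disjoint from $\al$
preserve $H^\al_V$, where they generate the projective action of $M(\Si_\al)$.
This group contains the pure braids of the points $\al^+$ and $\al^-$, whose
colors are $V$ and $V^*$. Erasing these two points gives $\Si^-$. So the action
on $H^\al_V$ is irreducible, by Prop. \ref{twopoints}.

Let $U\neq 0$ be an $\A$-submodule of $H(\Si)$. By Lemma \ref{generatinglemma},
$U\cap H^\al_V=\Pi^\al_VU$ is nonzero. Hence $U$ contains $H^\al_V$. If the
submodule $U^\perp$ were nonzero, it would contain $H^\al_V$ for the same
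reason. Thus $U=H(\Si)$, and the claim follows from Burnside's theorem.
\end{proof}

\begin{example}\label{genuszero}
The theorem fails in genus 0, even for $M(\Si)$. Take $SU(4)_k$ with $k\geq 5$,
$\la=(2,2,1,0)$ and $\nu=(5,3,2,1)$. The sphere with colors $\la,\la,V,\nu^*$
has the space $\Hom(V_\nu,V_\la\otimes V_\la\otimes V)$. As $\nu_1=2\la_1+1$,
the only possible intermediate label is $(4,3,2,1)$ for $V_\la\otimes V_\la$,
and $(3,2,1,0)$ for $V_\la\otimes V$. So the two Dehn twists which generate
$M(\Si)$ act by scalars. But the space has dimension 2, by the
Littlewood-Richardson rule.
\end{example}

\section{Density}

In this section $\Cl=PSU(N)_k$, with $N,k\geq 2$ coprime. Then $\ka\geq 5$, and
all state spaces in positive genus are nonzero. We have
$V\otimes V^*=\1\oplus V_\ad$, and $r=\theta_\ad=q^{2N}$ is a primitive $\ka$-th
root of unity. Let $G\subset U(H(\Si))$ be the closure of the group generated by
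the operators of $M(\Si)$ and the scalars. Let $\g\subset\End(H(\Si))$ be its
complexified Lie algebra. It is closed under taking adjoints. Our aim is to show
that $\g\supset\ssl(H(\Si))$.

\subsection{Three points}
We begin with surfaces which have more points of vector color.

\begin{lemma}\label{character}
Let $\Si$ have genus $g\geq 2$, and let $p$ have the color $V$. Assume that
$Z\in\End(H(\Si))$ satisfies $X_\gamma ZX_\gamma^{-1}=\chi(\gamma)Z$ for a
character $\chi$ of $\pi(\Si,p)$. Then $Z$ is a scalar.
\end{lemma}

\begin{proof}
Let $Z\neq 0$. Its kernel is a submodule, so $Z$ is invertible by Theorem
\ref{surject}. Let $\al$ be nonseparating, and let $\gamma$ be the loop around
$\al^+$. It acts as the identity on $H^\al_0$. So it acts by the scalar
$\chi(\gamma)$ on the nonzero $\A_\al$-module $ZH^\al_0$. By Lemma
\ref{generatinglemma}(a) and Lemma \ref{runs}(b), this module lies in $H^\al_0$,
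and $\chi(\gamma)=1$. Every nonseparating simple loop arises in this way, and
these loops generate $\pi(\Si,p)$. Hence $\chi=1$, and $Z$ is a scalar by
Theorem \ref{surject}.
\end{proof}

\begin{proposition}\label{threepoints}
Let $\Si$ have genus $g\geq 2$, and let three of its marked points $p_1,p_2,p_3$
have the colors $V,V^*,V$. Then $\g\supset\ssl(H(\Si))$.
\end{proposition}

\begin{proof}
Place the three points in a row inside a disc. Let $e$ and $f$ be the
projections onto $\1$ for the pairs $p_1,p_2$ and $p_2,p_3$. They satisfy
$efe=d_V^{-2}e$ and $fef=d_V^{-2}f$, with $d_V>1$. So $e,f,ef,fe$ span an
algebra $M_2$ of $2\times 2$ matrices. Let $D$ be a disc around $p_1$ and $p_2$,
and let $\Gamma\subset\pi(\Si,p_3)$ consist of the loops outside of $D$. We have
the $\Gamma$-invariant decomposition
$$H(\Si)=W_0\oplus W_1,\qquad W_0=eH(\Si),\quad W_1=(1-e)H(\Si).$$
Here $W_1$ is the space in which $p_1$ and $p_2$ are replaced by one point of
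color $\ad$. By Theorem \ref{surject}, $\Gamma$ acts irreducibly on $W_1$.

{\it Step 1: The space $Y=\g\cap\Hom(W_0,W_1)$ contains $(1-e)fe\neq 0$.}
The full twists of the two pairs are multiples of $\tau=1+(r^{-1}-1)e$ and
$\tau'=1+(r^{-1}-1)f$. In the projective unitary group $SO(3)$ of $M_2$ they
give rotations of order $\ka$ about different axes. The cosine of the angle
between the axes is $2d_V^{-2}-1$. For $\ka\geq 6$, no proper closed subgroup of
$SO(3)$ contains two such rotations. For $\ka=5$ the only candidate is the
icosahedral group. But then $d_V=(1+\sqrt5)/2$ and the cosine is $2-\sqrt5$,
while it is $\pm1/\sqrt5$ for two five-fold axes of an icosahedron. Taking
commutators, we see that $\g$ contains $\ssl_2=[M_2,M_2]$. This proves the
claim.

{\it Step 2: $Y$ is a left module over a noncommutative algebra.}
Let $m$ be the operator of the loop of $p_3$ around $D$. It acts as the identity
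on $W_0$, and so do its $\Gamma$-conjugates. As $Y$ is stable under conjugation
by $\Gamma$, it is a left module over the $*$-algebra $\K\subset\End(W_1)$
generated by these conjugates.

To see that $\K$ is not commutative, cut a handle and take the summand of $W_1$
with label $V$. Consider a disc containing the point of color $\ad$, the point
$p_3$ and the new point of color $V^*$. Let $m'$ be the loop of $p_3$ around the
latter. By Lemma \ref{nonvanishing}, the representation
$\Hom(V_\ad,V_\ad\otimes V\otimes V^*)$ of $m$ and $m'$ appears in $W_1$. It has
a basis of paths $\ad\to\mu\to\ad$, and there are at least two of them by Lemma
\ref{runs}(b). In this basis $m$ is diagonal with distinct eigenvalues. Up to a
scalar, $m'=1+(r^{-1}-1)P$, where $P$ is the rank 1 projection given by
$\1\subset V\otimes V^*$. The diagonal entries of $P$ are $d_\mu/(d_\ad d_V)$,
so all its entries are nonzero. If $m'mm'^{-1}$ commuted with $m$, then $m'$
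would be a monomial matrix. As all its off-diagonal entries are nonzero, it
would have size 2 and trace 0. This would mean $r=-1$, which is not the case.

{\it Step 3: $xy^*z\in Y$ for all $x,y,z\in Y$.}
The group $\Gamma$ normalizes $\K$ and permutes its simple components
transitively. So they all have the same size, which is at least 2 by Step 2.
Hence $\K$ contains matrix units $E_{ij}=E_{ji}^*$, $1\leq i,j\leq s$, with
$s\geq 2$ and $\sum E_{ii}=1_{W_1}$. Observe that
$$[[x,y^*],z]=xy^*z+zy^*x\ \in Y.$$
We may assume that $x\in E_{ii}Y$ and $z\in E_{jj}Y$. If $i\neq j$, the claim
follows by multiplying this element by $E_{ii}$. If $i=j$, choose $l\neq i$ and
write $y^*z=(E_{li}y)^*(E_{li}z)$. This reduces the claim to the first case.

{\it Step 4: $Y=\Hom(W_0,W_1)$.}
By Step 3, the span $\B$ of $Y$, $Y^*$, $YY^*$ and $Y^*Y$ is a $*$-algebra with
$(1-e)\B e=Y$. So we have to show that $\B=\End(H(\Si))$. By Step 1, $\B$
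contains $M_2$. The images of the elements of $Y$ span a nonzero
$\Gamma$-submodule of $W_1$, hence all of $W_1$. Therefore $1-e$ lies in the
span of $YY^*$. It follows that $\B$ contains $1$ and $\tau'$, and also $m$,
because $mY=Y$.

Let $\sigma$ be the half twist exchanging $p_1$ and $p_3$ for which $m$ is a
multiple of $\sigma^2\tau'$. The ratio of the two eigenvalues of $\sigma$ is
$-q^2\neq \pm 1$. So $\sigma$ is a polynomial in $\sigma^2$, and $\sigma\in\B$.
Let $S$ be the complement of the marked points other than $p_1$ and $p_3$. The
braid group of $p_1,p_3$ in $S$ is generated by $\Gamma$, $\tau'$ and $\sigma$.
Hence it normalizes $\B$. It acts on the commutant $\B'$ by conjugation, and
$\sigma$ acts trivially there. The kernel of the map from the pure braid group
to $\pi_1(S)\times\pi_1(S)$ is the normal closure of $\sigma^2$. For
$\gamma,\delta\in\pi(\Si,p_3)$, it contains the commutator of $\gamma$ and
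$\sigma\delta\sigma^{-1}$. So $\pi(\Si,p_3)$ acts on $\B'$ by commuting
unitaries. By Lemma \ref{character} all their joint eigenvectors are scalars.
Thus $\B'=\C1$, as required.

Finally, $\Hom(W_0,W_1)$ and its adjoint generate the Lie algebra
$\ssl(H(\Si))$.
\end{proof}

\subsection{One point}
Cutting a handle with the label $V$ produces the three points of Prop.
\ref{threepoints}. As in \cite{FLW} and \cite{LW}, we must then show that the
resulting simple factor does not act on the other summands. We do this by
counting constituents.

\begin{lemma}\label{counting}
Let $E=E_1\oplus\dots\oplus E_n$, with $n\geq 2$ and $\dim E_i\geq 2$. Let
$\z\subset\ssl(E)$ consist of the elements which are scalars on each $E_i$. If a
nontrivial simple $\ssl(E)$-module $F$ has at most $n$ distinct $\z$-weights,
then $F\cong E$ or $F\cong E^*$.
\end{lemma}

\begin{proof}
Choose a basis of $E$ adapted to the decomposition, and let $\zeta_i\in\z^*$ be
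the weight of $E_i$. The set of weights of $F$ is stable under permutations of
the coordinates, and its root strings are unbroken. So for all $i\neq j$ there
are two $\z$-weights with difference $\zeta_i-\zeta_j$. As $\dim\z=n-1$, the
$\z$-weights must be $n$ affinely independent points. In particular, no three of
them lie on a line.

If two coordinates of a weight of $F$ differed by at least 2, we could move them
into $E_1$ and $E_2$, and a root string would give three collinear $\z$-weights.
Hence $F$ is an exterior power $\bigwedge^jE$. If $2\leq j\leq\dim E-2$, there
is a weight with two ones in $E_1$ and two zeros in $E_2$. Exchanging them one
at a time again gives three collinear $\z$-weights. So $j=1$ or $j=\dim E-1$.
\end{proof}

For a subspace $U\subset H(\Si)$, we let $\ssl(U)$ act by zero on $U^\perp$.

\begin{lemma}\label{oneblock}
Let $\Si$ have genus $g\geq 4$ and a marked point $p$ of color $V$. Then
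$\ssl(H^\al_V)\subset\g$ for every nonseparating curve $\al$.
\end{lemma}

\begin{proof}
Let $G_\al\subset G$ be the closed subgroup generated by the scalars and the
twists about curves disjoint from $\al$, and put $E=H^\al_V$. By Prop.
\ref{threepoints}, $G_\al$ maps onto $U(E)$. So exactly one simple ideal $\h$ of
its complexified Lie algebra acts nontrivially on $E$, and $\h\cong\ssl(E)$.
Assume that $\h$ acts nontrivially on $H^\al_\la$. We have to show that $\la=V$.

The group $G_\al$ normalizes $\h$. An element $u\in G_\al$ acts on $\h$ like an
element $\bar u\in SU(E)$ which is proportional to $u_{|E}$. Moreover, $G_\al$
acts irreducibly on $H^\al_\la$, by Theorem \ref{surject}. Hence
$$H^\al_\la=F\otimes F',$$
where $F$ is a nontrivial simple $\h$-module, and $u$ acts as
$\bar u\otimes u'$ for some operator $u'$ on $F'$.

Let $\beta$ be a nonseparating curve on $\Si_\al$, and consider the loops of $p$
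which miss both $\al$ and $\beta$. The twice cut surface has genus $g-2\geq 2$.
By Theorem \ref{surject} and Lemma \ref{generatinglemma}(a), each of the spaces
$E$ and $H^\al_\la$ decomposes under these loops into $n=|I|$ nonzero,
irreducible and mutually nonisomorphic summands, indexed by the label of
$\beta$. The summands $E_\mu$ of $E$ have dimension at least 2, as one sees by
cutting a further handle. Let $\z$ be as in Lemma \ref{counting} for
$E=\bigoplus E_\mu$, and let $F_i$ be the $\z$-weight spaces of $F$. Each
$F_i\otimes F'$ is invariant under our loops, so there are at most $n$ of them.
By Lemma \ref{counting}, $F$ is $E$ or $E^*$. Then there are exactly $n$ spaces
$F_i\otimes F'$, and they are the irreducible summands of $H^\al_\la$.

The loop around $\beta^+$ acts as the identity on the summand with label 0. As
this summand has the form $F_i\otimes F'$, the loop acts on $F'$ by a scalar.
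Varying $\beta$, we see that all nonseparating simple loops, and hence all of
$\pi(\Si_\al,p)$, act on $F'$ by scalars. So $\dim F'=1$, by Theorem
\ref{surject}.

We now compare the eigenvalues of the loop around $\al^+$ on $H^\al_\la$ and on
$E$. By Lemma \ref{generatinglemma}(a), $\Spec(\la)$ agrees with $\Spec(V)$ or
with its set of inverses, up to a common factor. By Lemma \ref{runs}(b) this
forces $\la=V$.
\end{proof}

\begin{theorem}\label{dense}
Let $\Cl=PSU(N)_k$ with $N,k\geq 2$ coprime. Let $\Si$ be a surface of genus
$g\geq 4$ with a marked point $p$ of color $V$, and with any number of further
marked points of arbitrary colors. Then $\pi(\Si,p)$ and $M(\Si)$ have dense
images in $PU(H(\Si))$. The same holds for all $g\geq 2$ if two of the further
points have the colors $V$ and $V^*$.
\end{theorem}

\begin{proof}
Let $g\geq 4$. Assume that $\ssl(U)$ and $\ssl(U')$ lie in $\g$, and that
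$U\cap U'$ contains a unit vector $v$. Then $\g$ contains the rank 1 operators
$uv^*$ and $vu^*$ for all $u\in U+U'$ orthogonal to $v$. These generate
$\ssl(U+U')$. By Lemma \ref{oneblock} there is therefore a unique maximal
subspace $U_\al\supset H^\al_V$ with $\ssl(U_\al)\subset\g$. By uniqueness it is
invariant under the loops which miss $\al$.

Let $\al$ and $\beta$ be meridians of two different handles. Then
$H^\al_V\cap H^\beta_V\neq 0$ by Lemma \ref{nonvanishing}, and so
$U_\al=U_\beta$. Each standard generator of $\pi(\Si,p)$ misses $\al$ or
$\beta$. Hence $U_\al=H(\Si)$ by Theorem \ref{surject}, and $M(\Si)$ has dense
image. In the situation of the last sentence of the theorem, this is Prop.
\ref{threepoints}.

In both cases the closure of the image of $\pi(\Si,p)$ is a normal subgroup of
the simple group $PU(H(\Si))$. It is nontrivial by Theorem \ref{surject}, so it
is the whole group.
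\end{proof}

\begin{remark}
Dragging $p$ along a simple loop is a product of two commuting Dehn twists of
opposite signs, and these act with finite order. So Theorem \ref{dense} gives
dense representations of surface groups in which every simple loop has finite
order, and whose conjugacy classes are fixed by the mapping class group.
Examples of this kind with infinite image were first obtained in \cite{KS1} from
the $SO(3)$ theory.
\end{remark}

\subsection{General discussion}
The proof of Theorem \ref{surject} applies to any unitary modular category with
the properties (A)--(D), as long as $H(\Si^-)\neq 0$. We close with the cases
which are not settled here.

(a) In genus 1 we have not treated colorings with $H(\Si^-)=0$. In genus 0,
Prop. \ref{twopoints} gives a sufficient condition for irreducibility with
arbitrarily many arbitrary colors, and Example \ref{genuszero} shows that some
condition is needed. The bound $g\geq 4$ in Theorem \ref{dense} comes only from
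the two cuts in Lemma \ref{oneblock}, and we do not claim that it is sharp.

(b) We make no claim for surfaces without a point of color $V$. If there are no
marked points at all, nontrivial module categories over $\Cl$ are an obstruction
to irreducibility, see \cite{AF} and \cite{RR}. Theorem \ref{surject} shows that
a single point of vector color removes every such obstruction, also at the
exceptional levels.

(c) For spin groups the vector representation does not generate the category, so
(A) fails. For the 7-dimensional representation of $G_2$ the braiding has four
eigenvalues in general, so (B) fails. Assumption (B) was used only in Lemma
\ref{layers}. An extension to exceptional types would thus require new proofs of
Prop. \ref{twopoints} and Prop. \ref{alleigenvalues}.

\end{document}
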